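\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ad}{\mathsf a}
\newcommand{\rmd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\hE}{\widehat E}
\newcommand{\hP}{\widehat P}

\title[Fourth-order surface diffusion]{Derivation of fourth-order surface diffusion from volume-preserving lattice dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the hydrodynamic limit, on the time scale $N^4$, for two one-dimensional lattice models that conserve both the mass and the centre of mass. The first is the solid-on-solid model of a crystal surface with Arrhenius rates. For it we confirm the equation predicted by Krug, Dobbs and Majaniemi and by Marzuola and Weare. The second is an exclusion process whose rates are an infinite series of kinetic constraints. In both cases the limit is the unique weak solution of $\partial_t\rho=-\partial_y^4\sigma'(\rho)$, where $\sigma$ is the surface tension. The result holds for all times and does not require local equilibrium at time zero.
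\end{abstract}

\maketitle

\section{Introduction}

This article is about hydrodynamic limits in which the macroscopic equation has order four. Such equations have been used since Mullins \cite{Mul} to describe a crystal whose atoms move along its surface without evaporating. The problem we consider is to derive them from a stochastic dynamics of \emph{integer} heights. We solve it in one space dimension for the standard broken-bond model, and for an exclusion process built for the purpose.

\subsection{Surface diffusion and hydrodynamic limit}

A surface is a sequence of columns of atoms, with heights $u_x\in\Z$. Atoms hop from column to column, so the volume is conserved. The slopes $\eta_x=u_{x-1}-u_x$ then form a lattice gas with two conserved quantities, the mass $\sum_x\eta_x$ and the centre of mass $\sum_xx\eta_x$. Because of the second one, a profile of length $N$ relaxes in a time of order $N^4$.

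The drift of the empirical measure thus carries a factor $N^4$. Summation by parts moves three derivatives to the test function in the models below, and a factor $N$ is left. Local equilibrium does not determine the limit of this term. One has to identify the correction to local equilibrium of relative size $1/N$.

\subsection{Comparison with previous literature}

Krug, Dobbs and Majaniemi \cite{KDM} studied the solid-on-solid model with Arrhenius rates. Assuming local equilibrium, they obtained a fourth-order equation whose mobility does not depend on the slope. Marzuola and Weare \cite{MW} formulated this as a scaling limit, their smooth scaling regime, and supported it by formal arguments and simulations. See \cite{Sp} for the thermodynamic background and \cite{Kat} for a different scaling of related models.

The rigorous results that we know concern real-valued heights driven by Brownian noise. Nishikawa \cite{Ni} treated the conservative Ginzburg--Landau interface, and Savu \cite{Sa} a non-gradient model in one dimension. In Nishikawa's model the chemical potential is the mean of a local function, and the drift is an exact fourth difference. There is no such identity in our models.

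For exclusion variables, Funaki \cite{Fu} proposed area-preserving dynamics of Young diagrams and conjectured a fourth-order limit. Lattice gases conserving the centre of mass also appear in physics as models of fracton hydrodynamics \cite{GLN,FSD,HLR}. With moves of bounded range they have frozen phases \cite{MKH}. To the best of our knowledge, no nonlinear hydrodynamic limit on the scale $N^4$ has been proved for any of these discrete models.

Our starting point is the work of Cardoso, Gon\c calves and Nahum \cite{CGN}, which builds on \cite{GLT,GNS}; see also \cite{Na}. They obtain non-polynomial fractional diffusions by summing a series of constrained rates, each made of products of occupation variables over a window. The coefficients of the series select the nonlinearity, and the sum keeps a gradient structure. Their replacement lemma rests on a moving particle lemma, in which a forbidden move is routed through an auxiliary site and the position of that site is averaged.

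\subsection{Our contributions}

We use both ideas at order four. For exclusion variables the chemical potential is $\log\frac{\rho}{1-\rho}$, which is not a polynomial. We reach it with a series of constraints in which the window of length $k$ has coefficient $1/k$. This choice makes the mobility equal to one in every configuration, and it leads to a representation of the drift through a random function $m$, the chemical potential felt by one atom (Proposition \ref{prop:drift}). The Arrhenius model has the same representation.

To identify $m$ we need to add a single atom, which the dynamics forbids. We take the atom from an auxiliary column and average over that column (Lemma \ref{lem:global}). This gives the block estimates, and the same pairing gives the correction of size $1/N$. No spectral gap estimate is used. Two degeneracies have to be excluded along the way. In the exclusion process the surface might have too few corners, and in the solid-on-solid model it might have vertical cliffs.

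The outcome is Theorem \ref{thm:main}. It allows deterministic initial configurations, profiles taking the values $0$ and $1$, and discontinuous surfaces. The entropy bound and the scheme of the block estimates come from \cite{GPV}. The use of a negative Sobolev norm to exploit monotonicity is classical for interface models \cite{FS,Ni}. Defining rates by prescribing flows on the configuration graph is discussed in \cite{DG}.

\subsection{Remarks and open questions}

Our proof is one-dimensional, and we do not treat two-dimensional surfaces. The rates of our exclusion process are not those of \cite{Fu}. For general rates the mobility should depend on the slope through a variational formula, and that conjecture is not settled here. Fluctuations around the limit are also left open.

\subsection{Outline of the article}

Section \ref{sec:model} contains the models and the main theorem. In Section \ref{sec:heur} we explain where the equation comes from, prove two exact identities and state the Replacement Lemma. Sections \ref{sec:energy} and \ref{sec:tight} give the energy estimates and tightness. Limit points are characterized in Section \ref{sec:char}. The Replacement Lemma is proved in Section \ref{sec:repl}, and uniqueness in Appendix \ref{app:uniq}.

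\section{Microscopic models and main results}\label{sec:model}

\subsection{Stochastic setup}

Let $\T_N=\Z/N\Z$ and $\T=\mathbb R/\Z$. The state space is $\Omega_N=I^{\T_N}$, and $\pi$ is the product probability measure with marginals proportional to a weight $w$. We consider two cases:
\begin{itemize}
\item[(S)] $I=\Z$ and $w(n)=e^{-\beta|n|}$, with $\beta>0$ fixed;
\item[(E)] $I=\{0,1\}$ and $w\equiv1$.
\end{itemize}
The \emph{bond} $b\in\T_N$ joins the sites $b$ and $b+1$. The map $\ad_b$ lowers $\eta_b$ by one and raises $\eta_{b+1}$ by one. In terms of heights, it adds an atom to column $b$. We call $b$ \emph{open} in $\xi$ if $\ad_b\xi\in\Omega_N$. For such $b$, let $b^+$ and $b^-$ be the next open bonds of $\xi$ to the right and to the left. Their distances from $b$, measured in these directions, are $k_b^+,k_b^-\in\{1,\dots,N\}$.

We write $\tau_x$ for translations and $E_f$ for the expectation under $f\pi$. Constants $C,c>0$ do not depend on $N$.

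\subsection{Infinitesimal generator}

\begin{definition}
For bounded $\varphi:\Omega_N\to\mathbb R$, let
\begin{equation}\label{gen}
(L\varphi)(\eta)=\sum_{b:\ \xi=\ad_b^{-1}\eta\in\Omega_N}\frac{\pi(\xi)}{\pi(\eta)}
\Big\{\frac{\varphi(\ad_{b^+}\xi)-\varphi(\eta)}{k_b^+}+\frac{\varphi(\ad_{b^-}\xi)-\varphi(\eta)}{k_b^-}\Big\},
\end{equation}
where $b^\pm$ and $k_b^\pm$ are computed in $\xi$.
\end{definition}

In words, an atom is detached and put on the nearest column, to the right or to the left, that can receive it. The rates are bounded and $\pi$ is reversible, with
\begin{equation}\label{form}
-\langle\varphi,L\psi\rangle_\pi=\sum_\xi\pi(\xi)\sum_{b\text{ open}}\frac{[\varphi(\ad_{b^+}\xi)-\varphi(\ad_b\xi)]\,[\psi(\ad_{b^+}\xi)-\psi(\ad_b\xi)]}{k_b^+}.
\end{equation}
For a density $f$ we set $D(f)=-\langle\sqrt f,L\sqrt f\rangle_\pi$.

\begin{exmp}[Arrhenius dynamics]\label{ex:S}
In case (S) every bond is open. The top atom of column $b$ jumps to each adjacent column at rate $e^{2\beta(1-n_b)}$, where
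\[
n_b=\mathbf 1\{u_{b-1}\ge u_b\}+\mathbf 1\{u_{b+1}\ge u_b\}
\]
is its number of lateral neighbours. Up to a constant change of time, this is the model of \cite{KDM}.
\end{exmp}

\begin{exmp}[A series of constraints]
In case (E) a bond is open when it carries the pattern $10$. For $2\le k\le N-2$, the values at the sites $x,x+1,x+k,x+k+1$ change from $0110$ to $1001$, or back, at rate
\[
\frac1k\,c^{(k)}_x(\eta),\qquad c^{(k)}_x(\eta)=\sum_{a=0}^{k-2}\ \prod_{i=2}^{a+1}(1-\eta_{x+i})\prod_{i=a+2}^{k-1}\eta_{x+i}.
\]
The term $k=2$ is the usual pair hopping $0110\leftrightarrow1001$. Any truncation of the series at a fixed $k$ freezes all configurations made of long runs. The coefficients $1/k$ give, under the Bernoulli measure of any density $\rho\in(0,1)$, the static mobility
\[
\rho^2(1-\rho)^2\sum_{k\ge2}k^2\cdot\frac1k\sum_{a=0}^{k-2}(1-\rho)^a\rho^{k-2-a}=1 .
\]
\end{exmp}

\subsection{Hydrodynamic equation}

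The equilibrium states are product measures $\nu_\theta$, indexed by the parameter $\theta$ described below. The function $\varrho(\theta)$ is the mean of $\eta_0$ under $\nu_\theta$.
\[
\begin{array}{c|c|c|c|c|c}
&\Theta&\nu_\theta(\eta_0=n)&\varrho(\theta)&\Lambda(\theta)&\chi(\theta)\\ \hline
\text{(S)}&[e^{-\beta},e^{\beta}]&\propto w(n)\theta^n&\dfrac{\theta-\theta^{-1}}{2\cosh\beta-\theta-\theta^{-1}}&\log\theta&\theta\\[3mm]
\text{(E)}&[0,1]&\theta^n(1-\theta)^{1-n}&\theta&\log\dfrac{\theta}{1-\theta}&\theta(1-\theta)
\end{array}
\]
In case (S), $\nu_\theta$ and $\varrho(\theta)$ are defined only in the interior $\Theta^\circ$. In both cases $\Lambda'=1/\chi$, and $\varrho$ is increasing with a bounded Lipschitz inverse $\Xi$. The \emph{surface tension} $\sigma$ is the convex function on $\varrho(\Theta^\circ)$ with $\sigma'=\Lambda\circ\Xi$. Our equation is
\begin{equation}\label{pde}
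\partial_t\rho=-\partial_y^4\,\sigma'(\rho)\qquad\text{on }[0,T]\times\T,
\end{equation}
where $T>0$ is arbitrary.

A finite signed measure $\rho$ on $\T$ is called \emph{regular} if it has a continuous density with values in $\varrho(\Theta^\circ)$ and $\sigma'(\rho)\in H^2(\T)$.

\begin{definition}\label{def:weak}
A family $(\rho_t)_{t\in[0,T]}$ of signed measures with uniformly bounded total variation is a \emph{weak solution} of \eqref{pde} starting from $\rho_0$ if:
\begin{enumerate}
\item $\rho_t$ is regular for almost every $t$, and $\partial_y^2\sigma'(\rho)\in L^2([0,T]\times\T)$;
\item for every $t\in[0,T]$ and $G\in C^\infty(\T)$,
\[
\langle\rho_t,G\rangle=\langle\rho_0,G\rangle-\int_0^t\langle\partial_y^2\sigma'(\rho_s),G''\rangle\,\rmd s .
\]
\end{enumerate}
\end{definition}

\subsection{The main theorem}

Define
\[
\rho^N(\eta)=\frac1N\sum_x\eta_x\delta_{x/N},\qquad Y(\eta)=\frac1N\sum_x|\eta_x|.
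\]
Let $\mathbb P_{\mu_N}$ be the law of the process with generator $N^4L$ and initial distribution $\mu_N$, and let $\rho^N_t$ be its empirical measure at time $t$.

\begin{thm}\label{thm:main}
Let $\rho_0$ be a finite signed measure on $\T$. Suppose that $\langle\rho^N,G\rangle\to\langle\rho_0,G\rangle$ in $\mu_N$-probability for every $G\in C(\T)$. In case \textup{(S)}, suppose that the laws of $Y$ under $\mu_N$ are tight. In case \textup{(E)}, suppose that $0<\langle\rho_0,1\rangle<1$. Then \eqref{pde} has a unique weak solution $(\rho_t)$ starting from $\rho_0$, and
\[
\lim_{N\to\infty}\mathbb P_{\mu_N}\big(|\langle\rho^N_t,G\rangle-\langle\rho_t,G\rangle|>\delta\big)=0
\]
for all $t\in[0,T]$, $G\in C(\T)$ and $\delta>0$.
\end{thm}

\begin{cor}
Consider the periodic Arrhenius surface of Example \ref{ex:S}, at any $\beta>0$, and put $u^N(t,y)=N^{-1}u_{\lfloor Ny\rfloor}(N^4t)$. Suppose that $u^N(0,\cdot)$ has tight total variation and converges in probability in $L^1(\T)$ to a function $u_0$. Then, for every $t$, $u^N(t,\cdot)$ converges in probability in $L^1(\T)$ to the solution of
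\[
\partial_tu=-\partial_y^3\,\sigma'(\partial_yu),\qquad u(0,\cdot)=u_0 .
\]
By this we mean that $\int u(t,\cdot)=\int u_0$ and that $-\partial_yu$ is the weak solution of \eqref{pde}.
\end{cor}

\begin{proof}
We have $\rho^N_t=-\partial_yu^N(t,\cdot)$, and $\int u^N$ is conserved. The total variation stays tight by \eqref{Ybound} below. Bounded sets of $BV(\T)$ are relatively compact in $L^1(\T)$, so the claim follows from Theorem \ref{thm:main}.
\end{proof}

\subsubsection{Strategy of the proof}

We work with the laws of $\rho^N_t$ at single times. A \emph{cylinder function} is a function
\[
\Psi(\rho)=\Gamma(\langle\rho,G_1\rangle,\dots,\langle\rho,G_p\rangle),
\]
with $G_i\in C^\infty(\T)$ and $\Gamma$ smooth and compactly supported. We put $\mathrm D\Psi(\rho)=\sum_i\partial_i\Gamma\,G_i\in C^\infty(\T)$.

\begin{definition}\label{def:stat}
A \emph{statistical solution} starting from $\rho_0$ is a measurable family $(P_t)_{t\in[0,T]}$ of probability measures, all carried by a set of measures of bounded total variation, with the following properties. First, $P_0=\delta_{\rho_0}$. Second, $\rmd t\,P_t(\rmd\rho)$-almost every $\rho$ is regular, and $\int_0^T\!\int\|\partial_y^2\sigma'(\rho)\|_2^2\,\rmd P_t\,\rmd t<\infty$. Third, for every $t$ and every cylinder function $\Psi$,
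\begin{equation}\label{stat}
\int\Psi\,\rmd P_t=\Psi(\rho_0)-\int_0^t\!\!\int\big\langle\partial_y^2\sigma'(\rho),(\mathrm D\Psi(\rho))''\big\rangle\,P_s(\rmd\rho)\,\rmd s .
\end{equation}
\end{definition}

We show that every limit point is a statistical solution, and then apply the next lemma, which is proved in Appendix \ref{app:uniq}.

\begin{lem}\label{lem:uniq}
There is at most one statistical solution starting from $\rho_0$, and it consists of Dirac masses. In particular, there is at most one weak solution.
\end{lem}

\section{Heuristic derivation}\label{sec:heur}

\subsection{The chemical potential of one atom}

Let $f$ be a bounded density with respect to $\pi$. For $b$ open in $\xi$, put
\[
F_b(\xi)=f(\ad_b\xi),\qquad F_*(\xi)=\max_{b\text{ open}}F_b(\xi),
\]
with $F_*=0$ if no bond is open. If $F_*(\xi)>0$, let $m=m(\xi)\in C(\T)$ be the function that is affine between consecutive open bonds and satisfies
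\begin{equation}\label{defm}
m(b/N)=N\Big(\frac{F_b(\xi)}{F_*(\xi)}-1\Big)\qquad\text{for $b$ open}.
\end{equation}
Otherwise put $m=0$. Since $m$ vanishes somewhere, $\|m\|_\infty\le\|m'\|_2$. We write
\[
\hE_f[Z]=\sum_\xi\pi(\xi)F_*(\xi)Z(\xi),
\]
and we regard a cylinder function $\Psi$ as the function $\Psi(\rho^N(\cdot))$ on $\Omega_N$.

\begin{prop}\label{prop:drift}
For every cylinder function $\Psi$, uniformly in $f$,
\[
N^4E_f[L\Psi]=-\hE_f\big[\langle m',(\mathrm D\Psi)''\rangle\big]+O\big(N^{-1}\hE_f\|m'\|_2\big).
\]
\end{prop}

\begin{proof}
Adding an atom at $b$ changes $\langle\rho^N,G\rangle$ by $N^{-2}G_N(b/N)$, where $G_N(y)=N[G(y+1/N)-G(y)]$. Since $G_N'=G''+O(1/N)$, the mean value theorem gives
\[
\Psi(\ad_{b^+}\xi)-\Psi(\ad_b\xi)=N^{-2}\int_{b/N}^{(b+k_b^+)/N}\big[(\mathrm D\Psi(\rho^N(\xi)))''(y)+O(1/N)\big]\,\rmd y .
\]
On this interval $m'$ is constant, and
\begin{equation}\label{slope}
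\frac{F_{b^+}-F_b}{k_b^+}=N^{-2}F_*\,m'.
\end{equation}
The intervals tile $\T$. It remains to insert both formulas in \eqref{form}.
\end{proof}

This is the gradient property of the models. It is where the coefficients $1/k$ are used: by \eqref{slope}, no trace of the lengths $k_b^+$ is left in the drift.

Suppose for a moment that $f$ is proportional to $\exp\sum_x\lambda(x/N)\eta_x$, with $\lambda$ smooth. Then $F_b\approx f(\xi)(1+\lambda'(b/N)/N)$, so that $m'\approx\lambda''$. Since $\lambda=\sigma'(\rho)$, Proposition \ref{prop:drift} suggests \eqref{pde}. This paragraph is only a heuristic. The relation between $m$ and $\rho$ is proved in Proposition \ref{prop:ident}.

\subsection{Pairs of columns}

We introduce auxiliary rates $A_b$ and $R_b$ for adding and removing one atom, and a function $g_x=g(\eta_x)$:
\[
\begin{array}{llll}
\text{(S)}&g(n)=w(n-1)/w(n),&A_b=g_b,&R_b=g_{b+1};\\[1mm]
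\text{(E)}&g(n)=n,&A_b=\eta_b(1-\eta_{b+1}),&R_b=\eta_{b+1}(1-\eta_b).
\end{array}
\]
In case (S), $g(n)=e^\beta$ for $n\ge1$ and $g(n)=e^{-\beta}$ for $n\le0$. These functions are bounded. We have $A_b(\xi)>0$ exactly when $b$ is open, and $R_b(\eta)>0$ exactly when $\ad_b^{-1}\eta\in\Omega_N$. Under $\nu_\theta$, the means of $g_0$ and $A_0$ are $\theta$ and $\chi(\theta)$. Moreover,
\begin{equation}\label{AR}
\pi(\ad_b\xi)R_b(\ad_b\xi)=\pi(\xi)A_b(\xi),\qquad R_b-A_b=g_{b+1}-g_b .
\end{equation}
We may therefore define
\[
K=\sum_bA_b=\sum_bR_b,\qquad\kappa=K/N .
\]
The first identity in \eqref{AR} gives, for bonds at distance $|b-b'|\ge2$ and integrable $U$,
\begin{equation}\label{pair}
E_f[R_bA_{b'}U]=\sum_\xi\pi(\xi)A_b(\xi)A_{b'}(\xi)F_b(\xi)\,U(\ad_b\xi).
\end{equation}

\subsection{The Replacement Lemma}

A sequence of densities $f=f^N$ is \emph{admissible} if each $f$ is translation invariant and, for some constants $C_0$ and $\alpha>0$,
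\[
D(f)\le C_0N^{-3},\qquad f\le e^{C_0N},
\]
and in case (E) each $f$ is supported on $\{\alpha\le\langle\rho^N,1\rangle\le1-\alpha\}$.

For a local function $\psi$, put $\psi^\ell(x)=\ell^{-1}\sum_{j=1}^\ell\tau_{x+j}\psi$ and $\bar\psi(\theta)=E_{\nu_\theta}[\psi]$. The averages $g^\ell(x)$ and $\eta^\ell(x)$ are defined in the same way, and $\eps N$ stands for $\lfloor\eps N\rfloor$. In case (S) we also put $\zeta^{\pm,n}_x=\max(\pm\eta_x-n,0)$.

\begin{lem}[Replacement Lemma]\label{lem:repl}
Let $(f^N)$ be admissible.
\begin{enumerate}
\item[(i)] $E_f[1/\kappa]\le C$.
\item[(ii)] If $\psi$ is a bounded local function and $\bar\psi$ extends continuously to $\Theta$, then
\[
\lim_{\eps\to0}\limsup_{N\to\infty}E_f\big|\psi^{\eps N}(0)-\bar\psi(g^{\eps N}(0))\big|=0 .
\]
\item[(iii)] In case \textup{(S)}, for $n\ge1$ and $0<\eps<1/2$,
\[
\limsup_{N\to\infty}E_f\Big[\frac1N\sum_x\zeta_x^{\pm,n}\,\big|e^{\pm\beta}-g^{\eps N}(x)\big|\Big]\le C\Big(\sqrt\eps+\frac1n\Big).
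\]
\end{enumerate}
\end{lem}

The proof is given in Section \ref{sec:repl}. From the intervening sections it uses only \eqref{Ybound} and Lemma \ref{lem:moving}.

\section{Energy estimates}\label{sec:energy}

In case (E) we may condition $\mu_N$ on $\alpha\le\langle\rho^N,1\rangle\le1-\alpha$, for a small $\alpha$, since this event has probability tending to one. In case (S) we may condition on $Y\le M_0$. This event has probability arbitrarily close to one if $M_0$ is large, and by Lemma \ref{lem:uniq} the limit will not depend on $M_0$. From now on these conditions are assumed to hold almost surely at time zero.

Let $f_t$ be the density of the process at time $t$. Then $f_0\le e^{C_0N}$, and by reversibility $f_t\le e^{C_0N}$ for all $t$. Since $\pi(Y>y)\le C^Ne^{-\beta Ny/2}$ in case (S), and $Y\le1$ in case (E), there is $M$ such that
\begin{equation}\label{Ybound}
f\le e^{C_0N}\quad\Longrightarrow\quad E_f[Y^2]\le C,\qquad(f\pi)(Y>M)\le e^{-N}.
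\end{equation}
The relative entropy of $f_0\pi$ with respect to $\pi$ is at most $C_0N$. The usual bound on entropy production \cite[Appendix 1, Section 9]{KL} gives
\begin{equation}\label{entropy}
\int_0^TD(f_t)\,\rmd t\le CN^{-3}.
\end{equation}
As $D$ is convex and translation invariant, the average of $f_t$ over $t\in[0,T]$ and over translations is admissible.

Let $\osc(\xi)$ be the difference between the largest and the smallest value of $\sqrt{F_b(\xi)}$ over open bonds, and put $\mathcal E(f)=\sum_\xi\pi(\xi)\osc(\xi)^2$. If no bond is open, $\osc(\xi)=0$.

\begin{lem}[Moving one atom]\label{lem:moving}
For every bounded density $f$,
\[
\mathcal E(f)\le ND(f),\qquad\hE_f\|m'\|_2^2\le4N^3D(f).
\]
\end{lem}

\begin{proof}
Let $d(\xi)=\sum_{b\text{ open}}(\sqrt{F_{b^+}}-\sqrt{F_b})^2/k_b^+$, so that $D(f)=\sum_\xi\pi(\xi)d(\xi)$. Since $\sum_bk_b^+=N$, the Cauchy--Schwarz inequality gives $\osc^2\le Nd$. By \eqref{slope},
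\[
F_*^2\|m'\|_2^2=N^3\sum_{b\text{ open}}\frac{(F_{b^+}-F_b)^2}{k_b^+}\le4N^3F_*\,d .\qedhere
\]
\end{proof}

Next we compare two measures of the pair $(t,\xi)$. The first is $\hP_N(\rmd t,\xi)=\rmd t\,\pi(\xi)F_*(\xi)$, where $F_*$ and $m$ are built from $f_t$. For the second, take $t$ according to Lebesgue measure on $[0,T]$, take $\eta$ with law $f_t\pi$, choose $b$ with probability $R_b(\eta)/K(\eta)$, and set $\xi=\ad_b^{-1}\eta$.

\begin{lem}\label{lem:compare}
The total variation distance between these two measures is $O(1/N)$. Moreover, $\int\|m'\|_2^2\,\rmd\hP_N\le C$.
\end{lem}

\begin{proof}
The second claim follows from \eqref{entropy} and Lemma \ref{lem:moving}. For the first, fix $f=f_t$ and put $\bar F=K^{-1}\sum_bA_bF_b$, with $\bar F=0$ if no bond is open. By \eqref{AR},
\[
\sum_\xi\pi(\xi)\bar F(\xi)Z(\xi)=E_f\Big[\sum_b\frac{R_b(\eta)}{K(\ad_b^{-1}\eta)}Z(\ad_b^{-1}\eta)\Big].
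\]
Removing an atom changes $K$ by at most $C$, and both values of $K$ are at least $c$. So $\bar F\pi$ is within $CE_f[1/K]$ of the law of $\ad_b^{-1}\eta$ in total variation. In particular, its mass is bounded. Also,
\[
0\le F_*-\bar F\le2\osc\sqrt{F_*}\le2\osc\big(\sqrt{\bar F}+\osc\big),
\]
so that $\sum_\xi\pi(F_*-\bar F)\le C(\sqrt{\mathcal E(f)}+\mathcal E(f))$. We integrate in $t$ and use \eqref{entropy}, Lemma \ref{lem:moving} and Lemma \ref{lem:repl}(i).
\end{proof}

\section{Tightness}\label{sec:tight}

The signed measures of total variation at most $M$ form a compact metrizable set in the weak topology. By \eqref{Ybound}, $\rho^N_t$ lies in this set with probability tending to one.

For a cylinder function $\Psi$ and $s<t$, Proposition \ref{prop:drift} and Lemma \ref{lem:compare} give
\[
\big|E_{f_t}[\Psi]-E_{f_s}[\Psi]\big|\le C\int_s^t\hE_{f_r}\|m'\|_2\,\rmd r\le C\big(t-s+N^{-1}\big)^{1/2}.
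\]
Hence every subsequence has a further subsequence along which the law of $\rho^N_t$ converges, for each $t\in[0,T]$, to a probability measure $P_t$. Clearly $P_0=\delta_{\rho_0}$.

We also keep track of the empirical measures $N^{-1}\sum_x\tau_x\psi\,\delta_{x/N}$ for $\psi=g_0$ and $\psi=A_0$. In case (S) we add, for all $n\ge1$, the functions
\[
\zeta_0^{\pm,n},\qquad|\eta_0|\wedge n,\qquad(\eta_0\wedge n)\vee(-n).
\]
Under $\hP_N$, the variables $t$, $\rho^N$, $m\in C(\T)$ and these measures are jointly tight. Here we use Lemma \ref{lem:compare} and the compact embedding of $H^1(\T)$ in $C(\T)$. Passing to a further subsequence, they have a joint limit $\hP$, of total mass $T$. We write $\hE$ for the integral with respect to $\hP$. Then $\hE\|m\|_{H^1}^2\le C$, and $\|m\|_\infty$ is uniformly integrable along the sequence.

Removing one atom changes each empirical measure by $O(1/N)$ in total variation. By Lemma \ref{lem:compare}, the marginal of $\hP$ on $t$ and the empirical measures is therefore also the limit of the corresponding marginal of $\rmd t\,f_t\pi$. In particular, $(t,\rho)$ has law $\rmd t\,P_t(\rmd\rho)$.

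Let $\bar m=\bar m(t,\rho)\in H^1(\T)$ be the conditional expectation of $m$ given $(t,\rho)$. Write $\langle m',G''\rangle=-\langle m,G'''\rangle$ and pass to the limit in Proposition \ref{prop:drift}. We obtain
\begin{equation}\label{limeq}
\int\Psi\,\rmd P_t=\Psi(\rho_0)-\int_0^t\!\!\int\big\langle\bar m',(\mathrm D\Psi)''\big\rangle\,\rmd P_s\,\rmd s,\qquad\hE\|\bar m'\|_2^2\le C .
\end{equation}

\section{Characterization of limit points}\label{sec:char}

The limit of the empirical measure of $g$ has a density $\theta:\T\to\Theta$. Put $\theta^\eps(y)=\eps^{-1}\int_y^{y+\eps}\theta$. By Lemma \ref{lem:repl}(ii) and Lebesgue's differentiation theorem, each bounded $\psi$ in our list has limit $\bar\psi(\theta)\,\rmd y$, almost surely. (In case (S), the means of the two truncations extend continuously to $\Theta$, because $\nu_\theta$ escapes to $\pm\infty$ as $\theta\to e^{\pm\beta}$.) In particular $\kappa$ has the limit $\int\chi(\theta)\,\rmd y$, which we still call $\kappa$. It is positive almost surely, by Lemma \ref{lem:repl}(i).

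\begin{prop}\label{prop:const}
Almost surely under $\hP$, we have $\varrho(\theta)\in L^1(\T)$ and
\[
\rho=\varrho(\theta)\,\rmd y+\rho_+-\rho_- .
\]
In case \textup{(E)}, $\rho_\pm=0$. In case \textup{(S)}, $\rho_\pm$ is a nonnegative measure carried by the Lebesgue-null set
\[
\Big\{y:\ \liminf_{j\to\infty}\big|e^{\pm\beta}-\theta^{1/j}(y)\big|=0\Big\}.
\]
Consequently $\theta$ is a measurable function of $\rho$.
\end{prop}

\begin{proof}
In case (E), $g(\eta_0)=\eta_0$ and there is nothing to prove. Consider case (S). For every $n$, the limit of the empirical measure of $|\eta_0|\wedge n$ has mass at most $M$. By monotone convergence, $\theta\in\Theta^\circ$ almost everywhere, and $y\mapsto E_{\nu_{\theta(y)}}|\eta_0|$ is integrable. Hence the limit density of $(\eta_0\wedge n)\vee(-n)$ tends to $\varrho(\theta)$ in $L^1$ as $n\to\infty$.

The limit measures of $\zeta_0^{\pm,n}$ decrease, as $n\to\infty$, to measures $\rho_\pm\ge0$. Since $\eta_0=(\eta_0\wedge n)\vee(-n)+\zeta_0^{+,n}-\zeta_0^{-,n}$, we get the decomposition of $\rho$. Letting $N\to\infty$ and then $n\to\infty$ in Lemma \ref{lem:repl}(iii),
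\[
\hE\int|e^{\pm\beta}-\theta^\eps|\,\rmd\rho_\pm\le C\sqrt\eps .
\]
By Fatou's lemma, $\rho_\pm$ is carried by the stated set. This set is null, because $\theta^{1/j}\to\theta\in\Theta^\circ$ almost everywhere. So $\varrho(\theta)$ is the density of the absolutely continuous part of $\rho$, and it determines $\theta$.
\end{proof}

\begin{prop}\label{prop:ident}
Almost surely under $\hP$, the measure $\rho$ is regular and $\partial_y^2\sigma'(\rho)=\bar m'$.
\end{prop}

\begin{proof}
Fix $G\in C^\infty(\T)$, a cylinder function $\Psi$ and $\phi\in C([0,T])$. Write $G_b=G(b/N)$. We compute in two ways the limit of $\int_0^T\phi(t)E_{f_t}[\Psi Z_N]\,\rmd t$, where
\[
Z_N=\frac1N\sum_{b,b'}G_b\,(R_bA_{b'}-A_bR_{b'}).
\]

\textbf{I) Summation by parts.} Summing over $b'$ and using \eqref{AR},
\[
Z_N=\kappa\sum_bG_b(g_{b+1}-g_b)=-\frac\kappa N\sum_xG'(x/N)g_x+O(1/N).
\]
So the limit equals $-\hE[\phi\,\Psi\,\kappa\,\langle\theta,G'\rangle]$.

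\textbf{II) Exchange of the two columns.} The expression $R_bA_{b'}-A_bR_{b'}$ is antisymmetric in $(b,b')$. Thus the pairs with $|b-b'|\le1$ contribute
\[
\frac1N\sum_b(G_b-G_{b+1})(R_bA_{b+1}-A_bR_{b+1})=O(1/N)
\]
to $Z_N$. For the other pairs we use \eqref{pair}, \eqref{defm} and $\Psi(\ad_b\xi)=\Psi(\xi)+O(N^{-2})$. They give
\[
E_f\big[\Psi\,(R_bA_{b'}-A_bR_{b'})\big]=\frac1N\,\hE_f\Big[\Psi A_bA_{b'}\big(m(\tfrac bN)-m(\tfrac{b'}N)\big)\Big]+O(N^{-2}).
\]
After summation, putting back the pairs $|b-b'|\le1$ on the right costs $O(N^{-1}\hE_f\|m\|_\infty)$. By uniform integrability, the limit equals
\[
\hE\Big[\phi\,\Psi\iint G(y)\,\chi(\theta(y))\,\chi(\theta(y'))\,\big(m(y)-m(y')\big)\,\rmd y\,\rmd y'\Big].
\]

\textbf{III) Conclusion.} By Proposition \ref{prop:const}, $\theta$ and $\kappa$ are functions of $\rho$, so $m$ can be replaced by $\bar m$. We let $\phi$, $\Psi$ and $G$ vary in countable dense families and divide by $\kappa>0$. Almost surely, in the sense of distributions on $\T$,
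\begin{equation}\label{ode}
\theta'=\chi(\theta)\,(\bar m-\bar c),\qquad\bar c=\kappa^{-1}\int\chi(\theta)\,\bar m\,\rmd y .
\end{equation}
In particular $\theta$ has a Lipschitz version. We claim that it stays in $\Theta^\circ$.

In case (E), the values $0$ and $1$ are equilibria of \eqref{ode}. If $\theta$ took one of them it would be constant, and then $\kappa=0$.

In case (S), near the endpoints of $\Theta$ we have $|\varrho(\theta)|\ge c/\operatorname{dist}(\theta,\partial\Theta)$. If the Lipschitz function $\theta$ reached an endpoint, $\varrho(\theta)$ would not be integrable. This proves the claim, and Proposition \ref{prop:const} then gives $\rho_\pm=0$.

In both cases $\rho=\varrho(\theta)\,\rmd y$, and \eqref{ode} reads $\partial_y\Lambda(\theta)=\bar m-\bar c\in H^1(\T)$. Since $\Lambda(\theta)=\sigma'(\rho)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
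By \eqref{limeq} and Proposition \ref{prop:ident}, every limit point $(P_t)$ is a statistical solution starting from $\rho_0$. By Lemma \ref{lem:uniq}, it does not depend on the subsequence and $P_t=\delta_{\rho_t}$. Choosing $\Psi$ equal to $\langle\rho,G\rangle$ on the measures of total variation at most $M$, we see that $(\rho_t)$ is a weak solution. Convergence in law to a constant is convergence in probability.
\end{proof}

\section{Proof of the Replacement Lemma \ref{lem:repl}}\label{sec:repl}

In this section $f$ is admissible, so that $\mathcal E(f)\le CN^{-2}$ by Lemma \ref{lem:moving}.

\subsection{The number of corners}

We prove (i). In case (S), $\kappa\ge e^{-\beta}$. Consider case (E), where $\pi$ is uniform. A bond is a \emph{corner} if $A_b+R_b=1$, and on the support of $f$ we have $K\ge1$.

Let $\bar\rho=\langle\rho^N,1\rangle$. Define $u=u(\eta)$ by $u_{x-1}-u_x=\eta_x-\bar\rho$ and $\sum_xu_x=0$. Then $|u_b-u_{b'}|\le|b-b'|$, and summation by parts gives
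\begin{equation}\label{virial}
S:=\sum_b(R_b-A_b)u_b=\sum_x\eta_x(\eta_x-\bar\rho)=N\bar\rho(1-\bar\rho)\ge N\alpha(1-\alpha).
\end{equation}
Let $\mathcal P(\eta)$ be the set of pairs $(b,b')$ with $R_bA_{b'}=1$ and $|b-b'|\ge2$. For such a pair put
\[
\eta'=\ad_{b'}\ad_b^{-1}\eta,\qquad X=u_b-u_{b'}-1,\qquad W=q\Big(\frac{K(\eta)+K(\eta')}2\Big),
\]
where $q(s)=(s+K_0)^{-2}$ and $K_0\ge4$ will be chosen below. The constants in the next two steps do not depend on $K_0$.

\textbf{I) Upper bound.} Going from $\eta$ to $\eta'$ lowers $u_b$ by one and raises $u_{b'}$ by one. Hence the involution $(\eta,b,b')\mapsto(\eta',b',b)$ preserves $W$ and changes the sign of $X$. It follows that
\[
E_f\Big[\sum_{\mathcal P}WX\Big]=\frac12\sum_\eta\pi(\eta)\sum_{\mathcal P(\eta)}WX\,\big(f(\eta)-f(\eta')\big).
\]
We have $|X|\le CN$. With $\xi=\ad_b^{-1}\eta$,
\[
|f(\eta)-f(\eta')|\le\osc(\xi)\big(\sqrt{f(\eta)}+\sqrt{f(\eta')}\big).
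\]
The values of $K$ at $\xi$, $\eta$ and $\eta'$ differ by at most $2$. If any one of these three configurations is fixed, there are at most $K^2$ pairs, so their weights $W$ add up to at most $C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{vupper}
E_f\Big[\sum_{\mathcal P}WX\Big]\le CN\sqrt{\mathcal E(f)}\le C .
\end{equation}

\textbf{II) Lower bound.} Flipping a corner $b$ changes $K$ by
\[
\Delta_b=1-\#\{\text{corners among }b-1,\ b+1\}.
\]
If $|b-b'|\ge3$, then $K(\eta')-K(\eta)=\Delta_b+\Delta_{b'}$. There are at most $4K$ pairs with $R_bA_{b'}=1$ and $|b-b'|\le2$, and for them $|u_b-u_{b'}|\le2$. A Taylor expansion of $q$ at $K=K(\eta)$ therefore gives
\[
\sum_{\mathcal P}WX=q(K)KS+\tfrac12q'(K)\,S_1+O\big(q(K)K^2+q''(K)K^2N\big),
\]
where
\[
S_1=\sum_{b,b'}R_bA_{b'}(\Delta_b+\Delta_{b'})(u_b-u_{b'}).
\]
Two adjacent corners are of opposite types. Let $\mathcal N$ be the set of adjacent pairs $(b,b')$ with $R_bA_{b'}=1$, so that $|\mathcal N|\le2K$. Then
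\begin{gather*}
\sum_bR_b\Delta_b=\sum_bA_b\Delta_b=K-|\mathcal N|,\\
\sum_b(R_b-A_b)\Delta_bu_b=S-\sum_{\mathcal N}(u_b-u_{b'})=S+O(K).
\end{gather*}
Expanding the product in $S_1$, we find
\[
S_1=K\big(S+O(K)\big)+(K-|\mathcal N|)S=O(KN).
\]
Together with \eqref{virial}, this yields
\[
\sum_{\mathcal P}WX\ge\frac{NK}{(K+K_0)^2}\Big(\alpha(1-\alpha)-\frac C{K_0}\Big)-C .
\]
Fix $K_0$ so large that the bracket is positive. As $K\ge1$, the right side is at least $cN/K-C$. By \eqref{vupper}, $E_f[N/K]\le C$, which is (i).

\subsection{Global Moving Particle Lemma}

For a function $U$ on $\Omega_N$, let $\delta_bU$ be the supremum of $|U(\ad_b\xi)-U(\xi)|$ over the $\xi$ in which $b$ is open. Put $\Lip U=\sum_b\delta_bU$ and $\|U\|_f=E_f[U^2]^{1/2}$. The next lemma says that $\kappa f\pi$ nearly satisfies detailed balance for the addition of a single atom.

\begin{lem}\label{lem:global}
For every bond $b$ and every $U$,
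\begin{equation}\label{global1}
\big|E_f\big[\kappa\,(R_bU-A_b\,U\circ\ad_b)\big]\big|\le\frac CN\big(\|U\|_f+\Lip U\big).
\end{equation}
Consequently,
\begin{equation}\label{global2}
\big|E_f\big[\kappa\,U\,(g_{b+1}-g_b)\big]\big|\le\frac CN\big(\|U\|_f+\Lip U\big)+CE_f\big[A_b\,|U\circ\ad_b-U|\big].
\end{equation}
\end{lem}

\begin{proof}
The two expressions for $K$ give
\[
\kappa\,(R_bU-A_b\,U\circ\ad_b)=\frac1N\sum_{b'}\big(R_bA_{b'}U-A_bR_{b'}\,U\circ\ad_b\big).
\]
The three terms with $|b-b'|\le1$ satisfy the required bound. By \eqref{pair}, any other term of the sum has expectation
\[
\sum_\xi\pi A_bA_{b'}\Big\{(F_b-F_{b'})\,U(\ad_b\xi)+F_{b'}\big[U(\ad_b\xi)-U(\ad_{b'}\ad_b\xi)\big]\Big\}.
\]
The second part is at most $C\delta_{b'}U$ in absolute value, because $\sum_\xi\pi A_{b'}F_{b'}=E_f[R_{b'}]\le C$. For the first part we use
\[
|F_b-F_{b'}|\le\osc\cdot\big(\sqrt{F_b}+\sqrt{F_{b'}}\big),\qquad|U(\ad_b\xi)|\le|U(\ad_{b'}\xi)|+\Lip U .
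\]
By the Cauchy--Schwarz inequality and \eqref{AR}, it is at most $C\sqrt{\mathcal E(f)}\,(\|U\|_f+\Lip U)$. Averaging over $b'$ proves \eqref{global1}. Then \eqref{global2} follows from $R_b-A_b=g_{b+1}-g_b$.
\end{proof}

\subsection{One-block estimate}

We claim that, for $\psi$ as in (ii),
\begin{equation}\label{oneblock}
\lim_{\ell\to\infty}\limsup_{N\to\infty}E_f\Big[\big|\psi^\ell(0)-\bar\psi(g^\ell(0))\big|+\big|g^\ell(0)-\Xi(\eta^\ell(0))\big|\Big]=0 .
\end{equation}
Extend configurations periodically to $\Z$. Since $E_f|\eta_0|\le C$, the laws of $(\kappa,\eta)$ are tight. Consider a limit point, under which $\kappa>0$ almost surely by (i). Let $\mu$ be the law of $\eta$ weighted by $\kappa$ and normalized.

For a bounded local $U$, \eqref{global1} gives $\mu(R_bU)=\mu(A_b\,U\circ\ad_b)$. Fix a finite interval. By \eqref{AR}, the ratio between the $\mu$-probability of a configuration on this interval and its weight $\prod_xw(\eta_x)$ is invariant under the maps $\ad_b$ inside the interval. These maps and their inverses connect any two configurations with the same sum. Hence the ratio depends only on the sum, and $\mu$ is exchangeable.

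By de Finetti's theorem, $\mu$ is a mixture of i.i.d.\ laws. Their marginal $\nu$ is the limit of the empirical frequencies, which $\ad_b$ does not change. So almost every component satisfies the same identity as $\mu$. In case (E), every i.i.d.\ law is some $\nu_\theta$. In case (S), the function $v=\nu/w$ satisfies
\[
v(n)v(n')=v(n-1)v(n'+1)\qquad\text{for all }n,n'\in\Z .
\]
It is therefore a geometric sequence, and the component is $\nu_\theta$ with $\theta\in\Theta^\circ$.

Under $\nu_\theta$, the law of large numbers gives $\psi^\ell(0)\to\bar\psi(\theta)$, $g^\ell(0)\to\theta$ and $\Xi(\eta^\ell(0))\to\theta$. So the integrand in \eqref{oneblock} tends to zero $\mu$-almost surely. As $\kappa>0$, the same holds under the unweighted limit law. Dominated convergence proves \eqref{oneblock}.

\subsection{Two-blocks estimate}

Let $1\le r\le\eps N$ with $\eps<1/2$, and put $U=\Xi(\eta^\ell(r))-\Xi(\eta^\ell(0))$. A block sum changes only when an atom is added at one of the two bonds bounding the block. So $\delta_bU=0$ for all but four bonds, and for these $\delta_bU\le C/\ell$. Moreover,
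\[
g^\ell(r)-g^\ell(0)=\sum_bv_b\,(g_{b+1}-g_b),\qquad0\le v_b\le1,\quad\sum_bv_b=r .
\]
By \eqref{global2},
\[
\big|E_f\big[\kappa\,U\,(g^\ell(r)-g^\ell(0))\big]\big|\le C(\eps+\ell^{-1}).
\]
We replace $U$ by $g^\ell(r)-g^\ell(0)$, and remove $\kappa$ with (i) and the Cauchy--Schwarz inequality. This gives
\[
\big(E_f|g^\ell(r)-g^\ell(0)|\big)^2\le C\Big(\eps+\ell^{-1}+E_f\big|g^\ell(0)-\Xi(\eta^\ell(0))\big|\Big).
\]
Up to an error $O(\ell/(\eps N))$, the quantities $\psi^{\eps N}(0)$ and $g^{\eps N}(0)$ are the averages of $\psi^\ell(r)$ and $g^\ell(r)$ over $1\le r\le\eps N$. Let $N\to\infty$, then $\eps\to0$, then $\ell\to\infty$. By the last display, \eqref{oneblock} and the uniform continuity of $\bar\psi$, both $\psi^{\eps N}(0)$ and $\bar\psi(g^{\eps N}(0))$ are close to $\bar\psi(g^\ell(0))$ in $L^1(f\pi)$. This proves (ii).

\subsection{Steep slopes}

We prove (iii). Write $\zeta_x=\zeta_x^{\pm,n}$ and $J=\lfloor\eps N\rfloor$. If $\zeta_x>0$, then $g_x=e^{\pm\beta}$. Also
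\[
g^J(x)-g_x=\sum_{j=0}^{J-1}\Big(1-\frac jJ\Big)(g_{x+j+1}-g_{x+j}).
\]
Hence the nonnegative quantity inside the expectation in (iii) equals
\[
\mp\sum_bU_b\,(g_{b+1}-g_b),\qquad U_b=\frac1N\sum_{j=0}^{J-1}\Big(1-\frac jJ\Big)\zeta_{b-j}.
\]
Since $\kappa\ge e^{-\beta}$, we may multiply it by $\kappa$ and apply \eqref{global2} to each term.

For large $N$ we have $\Lip U_b\le C\eps$. Translation invariance and \eqref{Ybound} give
\[
E_f[U_b^2]\le E_f\Big[Y\cdot\frac1N\sum_{j<J}|\eta_{b-j}|\Big]\le\eps\,E_f[Y^2]\le C\eps .
\]
Finally, $U_b$ does not depend on $\eta_{b+1}$, so that $|U_b\circ\ad_b-U_b|\le N^{-1}\mathbf 1\{|\eta_b|\ge n\}$. Summing over the $N$ bonds, we obtain the bound $C\sqrt\eps+CE_f[Y]/n$. This ends the proof of Lemma \ref{lem:repl}. \qed

\appendix

\section{Uniqueness of weak solutions}\label{app:uniq}

\begin{proof}[Proof of Lemma \ref{lem:uniq}]
Let $(P_t)$ and $(\widetilde P_t)$ be statistical solutions starting from $\rho_0$. They may coincide. Both are carried by measures of bounded total variation, so \eqref{stat} applies to polynomials in finitely many Fourier coefficients $\hat\rho_k$. Applied to $\hat\rho_0$ and its square, it shows that the total mass is almost surely $\langle\rho_0,1\rangle$.

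For $k\ne0$, put
\[
e_k(t)=\iint|\hat\rho_k-\hat{\tilde\rho}_k|^2\,P_t(\rmd\rho)\,\widetilde P_t(\rmd\tilde\rho).
\]
Write $\lambda=\sigma'(\rho)$ and $\tilde\lambda=\sigma'(\tilde\rho)$. Expanding the square and applying \eqref{stat} to the real and imaginary parts of $\hat\rho_k$ and to $|\hat\rho_k|^2$, we find
\[
\frac{e_k(t)}{(2\pi k)^4}=-2\int_0^t\!\!\iint\operatorname{Re}\Big[(\hat\rho_k-\hat{\tilde\rho}_k)\,\overline{(\hat\lambda_k-\hat{\tilde\lambda}_k)}\Big]\,\rmd P_s\,\rmd\widetilde P_s\,\rmd s .
\]
The coefficients $\hat\rho_k$ are bounded, and $\sum_{k\ne0}|\hat\lambda_k|\le C\|\lambda''\|_2$. We may therefore sum over $k\neq0$. Since the masses agree, Parseval's identity gives
\[
\sum_{k\ne0}\frac{e_k(t)}{(2\pi k)^4}=-2\int_0^t\!\!\iint\big\langle\rho-\tilde\rho,\ \sigma'(\rho)-\sigma'(\tilde\rho)\big\rangle\,\rmd P_s\,\rmd\widetilde P_s\,\rmd s\le0,
\]
because $\sigma'$ is increasing. Thus $\rho=\tilde\rho$ almost surely under $P_t\otimes\widetilde P_t$, and the two measures are the same Dirac mass.

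If $(\rho_t)$ is a weak solution, then $(\delta_{\rho_t})$ is a statistical solution by the chain rule. This gives the last assertion.
\end{proof}

\end{document}
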